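\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cT{{\mathcal T}}
\def\cV{{\mathcal V}}
\def\sP{{\mathsf P}}
\def\et{{\rm et}}
\def\Hom{{\rm Hom}}
\def\Ext{{\rm Ext}}
\def\Lie{{\rm Lie}}
\def\SO{{\rm SO}}
\def\Fr{{\rm Fr}}

\title[Rational curves on elliptic surfaces]
{Rational curves on elliptic surfaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a non-isotrivial elliptic surface over $\bar\F_p$ with a section and
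rational base, of any geometric genus, every finite set of points in
smooth fibres lies on an irreducible rational curve. We prove this and
extend it to surfaces without a section and to elliptic Calabi--Yau
varieties.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and an algebraic closure $k$ of $\F_p$. Let
$\pi\colon X\to\P^1$ be an elliptic surface over $k$: it is smooth,
projective and relatively minimal, and its generic fibre is a smooth
curve of genus one. We call $X$ \emph{non-isotrivial} if the
$j$-invariant of the fibres is not constant. A \emph{multisection} is an
irreducible curve dominating $\P^1$, and the \emph{index} of $X$ is the
greatest common divisor of the degrees of the multisections. Write
$X^\circ$ for the union of the fibres whose support is a smooth curve of
genus one. The other fibres consist of rational curves.

Bogomolov and Tschinkel found that over $k$ a Kummer surface has a
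rational curve through every point, even when it is not uniruled
\cite{bt}, \cite{bt-k3}. They asked whether K3 surfaces and Calabi--Yau
varieties behave in the same way. We show that in the presence of an
elliptic fibration much more is true, and that the canonical class need
not be trivial. Our main result is:

\begin{thm}
\label{thm:main}
Let $X\to\P^1$ be a non-isotrivial elliptic surface over $k$ of index
prime to $p$, and let $m_1,\dots,m_s$ be the multiplicities of its
multiple fibres. The following are equivalent:
\begin{enumerate}
\item $\sum_i(1-1/m_i)<2$;
\item $X$ has a rational multisection;
\item every finite subset of $X^\circ(k)$ lies on an irreducible
rational curve in $X$.
\end{enumerate}
The implication $(2)\Rightarrow(3)$ holds whatever the index.
\end{thm}

In particular, (3) holds for every non-isotrivial surface with a
section, in every characteristic. These surfaces have Kodaira dimension
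one as soon as $p_g\ge2$. Over $\C$, a very general surface of this kind
has no rational multisection except its section \cite{ulmer17}.

Our curves come from Heegner points. We construct a large family of base
changes $\P^1\to\P^1$, each with a twist of the generic fibre whose
$L$-function vanishes to odd order. When the order is one, the
Gross--Zagier formula gives a section, and its $\ell$-adic class spans
the line fixed by Frobenius. Chebotarev's theorem allows us to move this
line. In Section~\ref{sect:points} we use this freedom to prescribe
values of the section, and in Section~\ref{sect:torsors} to split
torsors. Higher-dimensional varieties are treated in
Section~\ref{sect:appl}.

\section{Elliptic curves and their twists}
\label{sect:twists}

From now on $E$ is a non-isotrivial elliptic curve over $k(t)$. A
\emph{rational base change} is the pull-back along a non-constant,
possibly inseparable, map $\P^1\to\P^1$.

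We need coefficients for all primes $\ell$. A \emph{local system} on a
smooth variety over $\F_q$ is a lisse $\Q_\ell$-sheaf if $\ell\ne p$,
and an overconvergent $F$-isocrystal if $\ell=p$. The word
\emph{geometric} refers to extending scalars to $k$ in the first case,
and to forgetting Frobenius in the second. The following facts hold in
both cases; see \cite{deligne}, and \cite{abe}, \cite{ac}, \cite{crew}
for $\ell=p$.
\begin{itemize}
\item Local systems embed in a category of constructible complexes with
the six operations, base change for $Rf_!$, duality, the K\"unneth
formula and the trace formula. Constructible objects are local systems
on a dense open set.
\item Deligne's weight estimates hold, and pure local systems are
geometrically semisimple.
\item For a local system of weight $-1$ on an affine curve, the map
$H^1_c\to H^1$ has image of weight $0$, kernel of negative weights and
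cokernel of positive weights.
\end{itemize}
An abelian scheme $A$ gives a local system $H_\ell(A)$ of weight $-1$,
the dual of its relative $H^1$. For $\ell=p$ its slopes lie in $[-1,0]$;
see \cite{etesse} for overconvergence. For every $\ell$, the Tate module
$T_\ell A$ is formed with geometric points, and
$V_\ell A=T_\ell A\otimes\Q$. Frobenius elements are geometric.

\begin{lemm}
\label{lemm:mult}
After a rational base change, $E$ has a place of multiplicative
reduction.
\end{lemm}

\begin{proof}
Let $\tau$ be a local coordinate at a pole of $j(E)$. Then $E$ becomes a
Tate curve over a separable extension $k((z))$ of $k((\tau))$. Write
$\tau=\phi(z)$. If $\phi_1$ is a sufficiently long truncation of $\phi$,
Newton's lemma gives a uniformizer $z'$ with $\phi_1(z)=\phi(z')$. So the
base change $\tau=\phi_1(z)$ induces the same local extension.
\end{proof}

Assume then that $E$ has multiplicative reduction at $t_0\in\A^1$ and
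good reduction at $\infty$. Let $U\subset\A^1$ be the locus of good
reduction, and fix $t_1,\dots,t_r\in U(k)$ with $r\ge1$. Fix primes $m$
and $\ell$ such that either $m=2$, or $m=\ell\neq p$. Define a separable
map $h\colon\P^1\to\P^1$, $w\mapsto u$, of degree $m$ by
$$
u=w+w^{-1}\ \ (m=2),\qquad\qquad
w=z+z^{-1},\ \ u=z^m+z^{-m}\ \ (m\text{ odd}).
$$
It is unramified outside $u=\pm2,\infty$. Its Galois group $\Delta$ has
order $2$ if $m=2$, and is dihedral of order $2m$ otherwise. The inertia
groups above $u=2$ have order $2$, also when $p=2$.

Let $M$ be the kernel of the trace $h_*\Z\to\Z$ on
$\A^1\setminus\{\pm2\}$. Then $M\otimes\bar\Q$ is the sum of a set $R$
of distinct irreducible orthogonal representations of $\Delta$: the sign
character if $m=2$, and the $(m-1)/2$ representations of dimension two
if $m$ is odd. They are the eigenspaces of a self-adjoint action of
$\Q(\zeta_m+\zeta_m^{-1})$ on $M\otimes\Q$. Put
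$\Lambda=\Q_\ell(\zeta_m+\zeta_m^{-1})$. This field has degree $|R|$
over $\Q_\ell$.

Choose distinct $u_1,\dots,u_r\in k\setminus\{\pm2\}$ and points
$w_i\in h^{-1}(u_i)$. Let $\F_q$ be a field of definition of all these
data, including $\zeta_m$ if $m$ is odd, over which the reduction at
$t_0$ is split. For $d\ge r+2$ consider
$$
\sP=\{g(u)\text{ of degree}\le d:\ g(2)=t_0,\ g(u_i)=t_i\},
$$
an affine space of polynomials of dimension $n=d-r$. Its members are
non-constant. They have the form $g_*+(u-2)\prod_i(u-u_i)\cdot g'$, with
$g_*$ fixed and $g'$ an arbitrary polynomial of degree less than $n$.
Put
$$
B=\{(g,u)\in\sP\times\A^1:\ u\ne\pm2,\ g(u)\in U\},
\qquad \beta\colon B\to\sP .
$$
On $B$ we have the abelian scheme $\cA$ with fibres
$E_{g(u)}\otimes M_u$, and the local system $\cF=H_\ell(\cA)$. The
sections of $\cA$ over $B_g$ are the sections of $(g\circ h)^*E$ whose
trace under $h$ is zero. For a closed point $g$ with residue field
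$k_g$, let $A_g$ be the corresponding abelian variety over $F_g=k_g(u)$.

For $\ell\ne p$, the geometric monodromy of $V_\ell E$ is Zariski dense
in ${\rm SL}_2$ \cite[3.5.5]{deligne}. Hence, for \emph{every} $g$, the
groups $H^j_c(B_g,\cF)$ and $H^j(B_g,\cF)$ vanish for $j\ne1$. The same
holds for $\ell=p$: the $L$-function is the same polynomial, and weights
prevent cancellation between $H^1_c$ and $H^2_c$.

Let $S\subset\sP$ be a dense open set on which $g$ has degree $d$, is
\'etale over the bad places of $E$, and satisfies $g(-2)\in U$ if
$p\ne2$. A dimension count shows that such a set exists. Shrinking $S$,
we may assume that $R^1\beta_!\cF$ and $R^1\beta_*\cF$ are local systems
on $S$ and commute with base change. From now on, direct images are
restricted to $S$. We shrink $S$ and enlarge $q$ when convenient. Put
$$
\cV={\rm Im}\,(R^1\beta_!\cF\to R^1\beta_*\cF).
$$
This local system is pure of weight $0$. The polynomial
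$\det(1-T\,\Fr_g\mid\cV_g)$ has rational coefficients and is independent
of $\ell$. It is the $L$-function of $A_g$, with $T=1$ corresponding to
$s=1$. For $\ell\ne p$, the cup product is a non-degenerate symmetric
$\Lambda$-bilinear form on $\cV$, and
$\cV\otimes\bar\Q_\ell=\bigoplus_{\rho\in R}\cV_\rho$. In particular,
the eigenvalues of $\Fr_g$ are permuted by inversion. Let $V$ be the
stalk of $\cV$ at a geometric base point.

\begin{prop}
\label{prop:mono}
Let $\ell\ne p$, and let $d$ be even and large in terms of $m$ and $r$.
Then $N=\dim_\Lambda V$ is odd, $N\ge3$, and the image of $\pi_1(S_k)$
in ${\rm O}(V)$ contains an open subgroup of $\SO(V)$.
\end{prop}

\begin{proof}
By the Grothendieck--Ogg--Shafarevich formula, $N+4\dim\rho$ is the
degree of the conductor of $g^*V_\ell E\otimes\rho$. Let $f$ be the
degree of the conductor of $E$. The points $u\neq2$ above the bad places
contribute $(df-1)\dim\rho$. The places of good reduction contribute
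even numbers. At $u=2$, inertia acts on $\rho$ as $\epsilon$ (if $m=2$)
or as $1\oplus\epsilon$ (if $m$ is odd), for a ramified quadratic
character $\epsilon$. The summand $\epsilon$ contributes
$2+2\,{\rm Swan}(\epsilon)$, and the summand $1$ contributes $1$. In
both cases $N$ is odd.

Embed $\bar\Q_\ell$ in $\C$. For a power $q'$ of $q$ and
$g\in S(\F_{q'})$, let $\tau_\rho(g)$ be the trace of Frobenius on
$\cV_{\rho,g}$. We claim that, as $q'\to\infty$, the joint moments of
the $\tau_\rho$ of order at most $n$ tend to those of independent
standard Gaussian variables.

Take real numbers $c_\rho$ and put $\psi=\sum c_\rho\,{\rm tr}\,\rho$.
Let $a(t)=(q'+1-\#E_t(\F_{q'}))/\sqrt{q'}$ for $t\in U(\F_{q'})$, and
$a(t)=0$ for other $t$. For $g\in\sP(\F_{q'})$ set
$$
\tau(g)=-\frac1{\sqrt{q'}}\sum_{u\in\F_{q'}\setminus\{\pm2\}}
a(g(u))\,\psi(\Fr_u).
$$
This is a linear combination of traces of Frobenius on the summands of
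$H^1_c(B_g,\cF)$. It is therefore bounded uniformly in $g$ and $q'$, and
on $S$ it equals $\sum c_\rho\tau_\rho+O(q'^{-1/2})$. So we may compute
the moments of $\tau$ over all of $\sP(\F_{q'})$, omitting the terms
$u=u_i$. The values of a random $g$ at any $n$ of the remaining points
are independent and uniformly distributed. The bounded functions $a$ and
$\psi$ have mean $O(q'^{-1/2})$. Their mean squares tend to $1$ and to
$\sum c_\rho^2$, since $V_\ell E$ and the $\rho$ are geometrically
irreducible. Thus, up to order $n$, the moments of $\tau$ are those of a
sum of independent terms of size $O(q'^{-1/2})$, whose mean tends to $0$
and whose variance tends to $\sum c_\rho^2$. This proves the claim.

If the average trace of a local system of weight $0$ converges, then its
limit is the dimension of the geometric invariants. So these dimensions
are $1$ for $\cV_\rho^{\otimes2}$, $3$ for $\cV_\rho^{\otimes4}$, and
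$1$ for $\cV_\rho^{\otimes2}\otimes\cV_{\rho'}^{\otimes2}$ with
$\rho\ne\rho'$. It follows that $N\ge3$, that $\cV_\rho$ and
$\wedge^2\cV_\rho$ are geometrically irreducible, and that the
$\wedge^2\cV_\rho$ are pairwise non-isomorphic. The Lie algebra of the
image of $\pi_1(S_k)$ is a $\Q_\ell$-subrepresentation of
$\mathfrak{so}(V)$, and
$\mathfrak{so}(V)\otimes_{\Q_\ell}\bar\Q_\ell=\bigoplus\wedge^2V_\rho$.
The Galois group of $\Q_\ell$ permutes the summands transitively. Hence
this Lie algebra is $\mathfrak{so}(V)$ or $0$.

Suppose that it is $0$. Then the geometric monodromy is finite. Its
centralizer in ${\rm O}(V)$ is $\pm1$, so the image of $\pi_1(S)$ is
finite too. The rational number $x=\sum_\rho\tau_\rho(g)$ is then always
an integer. For every $b\ge1$ we get
$$
1=\cos2\pi x\le\sum_{j=0}^{2b}\frac{(-1)^j(2\pi x)^{2j}}{(2j)!}.
$$
If $4b\le n$, averaging gives $1\le\sum_{j=0}^{2b}(-2\pi^2|R|)^j/j!$.
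For large $b$ this is false, since the sum tends to $e^{-2\pi^2|R|}$.
\end{proof}

We fix such a $d$. By a Frobenius element at $g$ we mean any element of
the conjugacy class of $\Fr_g$ in $\pi_1(S)$. By Chebotarev's theorem,
the Frobenius elements at closed points are dense.

\begin{lemm}
\label{lemm:frob}
{\rm (a)} Let $\ell\ne p$, and let $\Omega\subset V$ be a non-empty open
set. There is a Frobenius element which has $1$ as a simple eigenvalue
over $\Lambda$ and fixes a non-zero vector in $\Omega$.

{\rm (b)} Let $m=2$. Every dense open subset of $S$ contains a closed
point $g_0$ such that $1$ is a simple eigenvalue of $\Fr_{g_0}$ on
$\cV_{g_0}$ and no other eigenvalue is a root of unity.
\end{lemm}

\begin{proof}
Take a non-isotropic $v\in\Omega$. Since $v^\perp$ has even dimension,
there are elements $\gamma\in\SO(V)$, arbitrarily close to $1$, which
fix $v$ and do not have the eigenvalue $1$ on $v^\perp$. By
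Proposition~\ref{prop:mono} we may take $\gamma$ in the monodromy group.
A Frobenius element close to $\gamma$ lies in $\SO(V)$, so it has the
eigenvalue $1$. This eigenvalue is simple and has an eigenvector close
to $v$. This proves (a).

Statement (b) does not depend on $\ell$, so we may take $\ell\ne p$.
Choose the Frobenius element above to be congruent to $1$ modulo
$\ell^2$ on a stable lattice. Its eigenvalues are then congruent to $1$
modulo $\ell^2$, and no other root of unity has this property.
\end{proof}

Sections are supplied by the Gross--Zagier formula over function fields,
which Qiu proved in all characteristics.

\begin{thm}[\cite{qiu}]
\label{thm:qiu}
Let $A$ be a non-isotrivial elliptic curve over a global function field
$F$.

{\rm (a)} If $L(A,s)$ has a simple zero at $s=1$, then $A(F)$ is
infinite.

{\rm (b)} Let $F'/F$ be a dihedral extension of degree $2m$, with $m$
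odd, and let $\rho$ be an irreducible two-dimensional representation of
its Galois group. Assume that $A$ has split multiplicative reduction at
a place with inertia groups of order $2$. If $L(A\otimes\rho,s)$ has a
simple zero at $s=1$, then $\rho$ occurs in $A(F')\otimes\C$.
\end{thm}

Part (a) follows from \cite[Theorem 1.2.2]{qiu}. Part (b) is the usual
consequence of the formula \cite[Theorem 1.2.1]{qiu}, as follows. The
representation $\rho$ is induced from a character $\omega$ of the
quadratic subfield, and $\omega$ is trivial on the id\`eles of $F$. The
sign is $-1$, so the Tunnell--Saito theorem gives an incoherent
quaternion algebra with non-zero local periods. The given place is
non-split in the quadratic subfield and $\omega$ is trivial there. So it
ramifies in this algebra and can serve as the place $\infty$ of
\cite{qiu}. The formula then shows that the $\omega$-component of a
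Heegner point has non-zero height.

\begin{coro}
\label{coro:rank}
If $1$ is a simple eigenvalue of $\Fr_g$ on $\cV_g$ over $\Lambda$, then
$A_g(F_g)$ is infinite.
\end{coro}

\begin{proof}
For $m=2$ apply (a) to the elliptic curve $A_g$. For $m$ odd apply (b)
to $g^*E$, the extension $k_g(z)/k_g(u)$ and the place $u=2$. The
representation $\rho$ has a non-zero vector fixed by $z\mapsto z^{-1}$.
So there is a non-torsion point over $k_g(w)$ of trace zero.
\end{proof}

\begin{lemm}
\label{lemm:kummer}
Let $A$ be an abelian variety over a field $F$ with perfect closure
$F^{\rm perf}$, and let $\ell$ be any prime. Suppose that a non-zero
multiple of $e\in H^1(F,T_\ell A)$ lies in the $\Z_\ell$-span of the
Kummer classes of $A(F)$. Then for every $\nu$ the class
$e\bmod\ell^\nu$ is the Kummer class of a point of $A(F^{\rm perf})$.
\end{lemm}

\begin{proof}
The two fields have the same Galois group, and there are exact sequences
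$$
0\to A(F^{\rm perf})/\ell^\nu\to H^1(F,A[\ell^\nu](\bar F))\to
H^1(F^{\rm perf},A)[\ell^\nu]\to0 .
$$
The image of $e$ in the inverse limit of the last groups is torsion, and
this limit is torsion-free.
\end{proof}

\begin{rem}
Ulmer used monodromy to find twists to which the Gross--Zagier formula
applies \cite{ulmer05}; see also \cite{djk} for ranks in families. The
determination of a monodromy group from its fourth moment is Larsen's
alternative, developed for families of this kind by Katz \cite{katz}.
\end{rem}

\section{Torsion points}
\label{sect:points}

\begin{thm}
\label{thm:points}
Let $t_1,\dots,t_r$ be places of good reduction of $E$, not necessarily
distinct, and let $x_i\in E_{t_i}(k)$. There exist a non-constant map
$f\colon\P^1\to\P^1$, points $s_i\in f^{-1}(t_i)$ and a section $Q$ of
$f^*E$ such that $Q(s_i)=x_i$ for all $i$.
\end{thm}

We use the construction of Section~\ref{sect:twists} with $m=2$, so that
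$\cA$ is a twist of $E$ by a quadratic character $\chi$. The prime
$\ell$ is arbitrary. If $\ell=p$, we assume for now that all $E_{t_i}$
are ordinary. Let $\sigma_i$ be the section $g\mapsto(g,u_i)$ of
$\beta$. The point $w_i$ identifies $\sigma_i^*\cA$ with the constant
curve $E_{t_i}$. Thus $\cL=\bigoplus_i\sigma_i^*\cF$ is geometrically
constant.

Since $R\beta_*\cF$ is concentrated in degree one, adjunction gives
$\Ext^1(\beta^*\cV,\cF)=\Hom(\cV,R^1\beta_*\cF)$. The inclusion of $\cV$
therefore defines an extension
\begin{equation}
\label{eqn:univ}
0\to\cF\to\cE\to\beta^*\cV\to0
\end{equation}
over $\beta^{-1}(S)$. For a closed point $g\in S$, base change and
weights give
$$
\Ext^1_{B_g}(1,\cF)=\Hom(1,R^1\beta_*\cF|_g)=\Hom(1,\cV_g).
$$
So every extension of the trivial object by $\cF$ on $B_g$ is the
pull-back of \eqref{eqn:univ} along a Frobenius-fixed vector of $\cV_g$.
The extensions $\sigma_i^*\cE$ together form an extension on $S$,
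\begin{equation}
\label{eqn:marked}
0\to\cL\to\tilde\cV\to\cV\to0 .
\end{equation}

Let $G$ be the geometric monodromy group of $\tilde\cV$ at a point
$o\in S(\F_q)$. For $\ell\ne p$ this is the Zariski closure of the image
of $\pi_1(S_k)$. For $\ell=p$ it is the Tannakian group of the
overconvergent isocrystal.

\begin{lemm}
\label{lemm:radical}
The group $G$ contains $1+\Hom(\cV_o,\cL_o)$.
\end{lemm}

\begin{proof}
We work geometrically. The local system $\cV$ is absolutely irreducible.
For $\ell\ne p$ this follows from Proposition~\ref{prop:mono}. It then
holds for $\ell=p$, because a pure local system is semisimple and the
dimension of its endomorphism algebra is determined by its Frobenius
traces. The kernel of $G\to{\rm GL}(\cV_o)$ is a subrepresentation of
$\Hom(\cV_o,\cL_o)$, so it equals $\Hom(\cV_o,L')$ for a subspace
$L'\subset\cL_o$. Suppose that $L'\neq\cL_o$, and let
$\lambda\colon\cL\to1$ be a non-zero map killing $L'$. The push-out of
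\eqref{eqn:marked} by $\lambda$ has the same monodromy group as $\cV$.
This group is reductive, so the push-out splits.

By construction, the class of \eqref{eqn:marked} is the composite
$\cV[-1]\to R\beta_*\cF\to\cL$, in which the second map is restriction
to the sections. The map $R\beta_!\cF\to R\beta_*\cF$ factors through
$\cV[-1]$. Hence the composite
$R\beta_!\cF\to\cL\xrightarrow{\lambda}1$ is zero. To get a
contradiction, it suffices to prove that the restriction map
\begin{equation}
\label{eqn:top}
H^{2n}_c(\beta^{-1}(S),\cF)\to H^{2n}_c(S,\cL)
\end{equation}
is surjective.

Let $B'\subset B$ be the complement of the sections $\sigma_i$, taken
over the whole of $\sP$. Put $Z=\{\pm2,u_1,\dots,u_r\}$. The functions
$u$ and $g(u)$, together with the non-constant coefficients of $g'$,
give an isomorphism
$$
B'\simeq(\A^1\setminus Z)\times U\times\A^{n-1},
$$
under which $\cF=\chi\boxtimes H_\ell(E)\boxtimes1$. The first two
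factors have compactly supported cohomology only in degree one. By the
K\"unneth formula, $H^{2n+1}_c(B',\cF)=0$. The complement
$\partial=\sP\setminus S$ has dimension at most $n-1$, and the fibres of
$B'\to\sP$ have compactly supported cohomology only in degree one. So
$H^{2n}_c(B'|_\partial,\cF)=0$. Excision now gives
$H^{2n+1}_c(B'|_S,\cF)=0$, and the cokernel of \eqref{eqn:top} embeds in
this group.
\end{proof}

Next we pass to \'etale sheaves. For $\ell\ne p$, put
$B^\et=\beta^{-1}(S)$ and $\cE^\et=\cE$, and similarly for the other
local systems. For $\ell=p$, shrink $S$ so that $\cV$ has constant
Newton polygon, and let $B^\et\subset\beta^{-1}(S)$ be the ordinary
locus of $\cA$. A convergent $F$-isocrystal with constant Newton polygon
has a slope filtration, and its graded piece of slope zero corresponds
to a lisse $\Q_p$-sheaf \cite[\S\S3--4]{kedlaya}. We denote this sheaf
by the superscript ``et''. This operation is exact and commutes with
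pull-back. For every $\ell$ we have $\cF^\et=V_\ell\cA$. The stalks of
\eqref{eqn:marked} give an exact sequence of representations of
$\pi_1(S)$,
$$
0\to L\to\tilde W\to W\to0,\qquad L=\bigoplus_iV_\ell E_{t_i}.
$$
For $\ell=p$, the eigenvalues of Frobenius on $W$ are those eigenvalues
on $\cV$ which are $p$-adic units. Let $\Gamma$ be the image of
$\pi_1(S)$ in ${\rm GL}(\tilde W)$.

\begin{lemm}
\label{lemm:open}
The group $\Gamma$ contains an open subgroup of $1+\Hom(W,L)$.
\end{lemm}

\begin{proof}
We first show that the Zariski closure $\bar\Gamma$ contains
$1+\Hom(W,L)$. For $\ell\ne p$ this is Lemma~\ref{lemm:radical}. For
$\ell=p$ we use D'Addezio's theorem \cite[Theorem 1.1.1]{daddezio}: for
an overconvergent $F$-isocrystal with constant slopes, the monodromy
group of the underlying convergent isocrystal is the stabilizer of the
slope filtration in the overconvergent monodromy group. By
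Lemma~\ref{lemm:radical}, the convergent group of $\tilde\cV$ contains
$1+\theta$ for every $\theta\colon\cV_o\to\cL_o$ compatible with the
slope filtrations. Every linear map between the pieces of slope zero is
induced by such a $\theta$. Finally, the functor from representations of
$\pi_1(S)$ to convergent isocrystals is an exact tensor functor. So,
after extension of scalars, the convergent group acts on the piece of
slope zero through $\bar\Gamma$. The assertion follows.

The Lie algebra of the $\ell$-adic Lie group $\Gamma$ is normalized by
$\bar\Gamma$. For $\xi\in\Lie\,\Gamma$ and $\theta\in\Hom(W,L)$ we
obtain
$$
[\theta,\xi]=(1+\theta)\xi(1-\theta)-\xi\in\Lie\,\Gamma .
$$
Take for $\xi$ the logarithm of a power of a Frobenius element which is
close to $1$. The weights of $W$ and $L$ are different, so
${\rm ad}\,\xi$ is invertible on $\Hom(W,L)$. Hence
$\Hom(W,L)\subset\Lie\,\Gamma$.
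\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
After a rational base change we may assume that the $t_i$ are distinct
and that $E$ has a multiplicative place. We choose the coordinate $t$ as
in Section~\ref{sect:twists}. All points of $E_{t_i}(k)$ are torsion.
Base changes can be composed and sections can be added, so we may assume
that the orders of the $x_i$ are powers of one prime $\ell$. It then
suffices to obtain $Q(s_i)=x_i$ up to points of order prime to $\ell$,
since we can multiply $Q$ by a suitable integer. If $\ell=p$, this
condition is empty at supersingular fibres, so we discard them. We may
assume that some $t_i$ remains and that $x_i\in E_{t_i}(\F_q)$.

Choose a lisse $\Z_\ell$-lattice $\cT\subset\cE^\et$ with
$\cT\cap\cF^\et=T_\ell\cA$. As $B^\et\to S$ has a section, the quotient
$\cT/T_\ell\cA$ is the pull-back of a stable lattice $W_0\subset W$. The
sheaves $\sigma_i^*\cT$ define a stable lattice
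$\tilde W_0\subset\tilde W$, which is an extension of $W_0$ by
$L_0=\bigoplus T_\ell E_{t_i}$. Choose $y\in L$ whose class in
$L/L_0=\bigoplus E_{t_i}(k)[\ell^\infty]$ is $(-x_1,\dots,-x_r)$.

\smallskip
\noindent\emph{Choice of the base change.}
Let $\gamma\in\Gamma$ be a Frobenius element at a point $g_0$ as in
Lemma~\ref{lemm:frob}(b). No eigenvalue of $\gamma$ on $L$ is a root of
unity. So every positive power of $\gamma$ has $1$ as a simple
eigenvalue on $\tilde W$, with the same eigenvector
$\tilde v\in\tilde W_0\setminus L$. Choose $\theta\in\Hom(W,L)$ sending
the image of $\tilde v$ to $y$. If $\gamma^a$ is close enough to $1$,
then by Lemma~\ref{lemm:open} the element
$$
\gamma'=(1+\theta)\gamma^a(1-\theta)
=(1+\theta-\gamma^a\theta\gamma^{-a})\,\gamma^a
$$
lies in $\Gamma$. It has $1$ as a simple eigenvalue, with eigenvector
$\tilde v+y$.

Let $\varphi\in\Gamma$ be a Frobenius element, at a closed point $g$,
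which is very close to $\gamma'$. In a small disc around $1$ it has
exactly one eigenvalue, and this eigenvalue occurs on $W$. The
eigenvalues on $W$ are permuted by inversion, so it equals $1$. Thus $1$
is a simple eigenvalue on $W$, and hence on $\cV_g$. Moreover, $\varphi$
fixes a vector close to $\tilde v+y$, which we can write as
$\tilde w+y$ with $\tilde w\in\tilde W_0$. Let $v\in W_0$ be the image
of $\tilde w$. The class of $y$ modulo $L_0$ is invariant under
$\Gamma$, so these properties do not depend on the path used to identify
the stalks at $g$ with $\tilde W$ and $L$.

\smallskip
\noindent\emph{Construction of the section.}
The vector $v$ is fixed by $\varphi$. Pulling back $\cT|_{B^\et_g}$
along it, we get a class $e(v)\in H^1(B_g^\et,T_\ell\cA)$. By
Corollary~\ref{coro:rank} there is a non-torsion point $P\in A_g(F_g)$.
The $1$-motive $[\Z\to\cA]$ defined by $P$ gives an extension of the
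trivial local system by $\cF$ on $B_g$. For $\ell=p$, this is the dual
Dieudonn\'e isocrystal of the $p$-divisible group of the $1$-motive. It
is overconvergent by \cite{trihan} and \cite[\S\S3--4]{ambrosi}, and its
piece of slope zero is the \'etale Kummer extension of $P$.

For every $\ell$, this extension is a pull-back of \eqref{eqn:univ}
along a fixed vector. Therefore the Kummer class of $P$ in
$H^1(B_g^\et,V_\ell\cA)$ equals $e(v_P)$ for some $v_P\in W^\varphi$.
This class is non-zero, because $A_g(F_g^{\rm perf})$ is finitely
generated \cite{ghioca}. As $W^\varphi$ is a line, $e(v)$ is a
$\Q_\ell$-multiple of the Kummer class of $P$. Choose $\nu$ such that
$\ell^\nu$ kills the $\ell$-primary parts of all the groups
$E_{t_i}(k_g)$. By Lemma~\ref{lemm:kummer}, $e(v)\bmod\ell^\nu$ is the
Kummer class of a point $Q\in A_g(F_g^{\rm perf})$. We regard $Q$ as a
section of $f^*E$, where $f(s)=g(h(s^{p^b}))$ for some $b\ge0$. Let
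$s_i$ be the point with $s_i^{p^b}=w_i$.

\smallskip
\noindent\emph{Values of the section.}
The equality of classes holds in the \'etale cohomology of $B_g^\et$,
since its $H^1$ injects into that of the generic point. Restrict it to
the points $u_i$. The Kummer class of $(Q(s_i))_i$ in
$H^1(k_g,L_0/\ell^\nu)$ is then given by the cocycle
$$
\varphi\mapsto(\varphi-1)\tilde w=-(\varphi-1)y .
$$
This is also the Kummer cocycle of the point $-y\bmod L_0=(x_i)_i$, as
one sees by dividing that point by $\ell^\nu$ in $L/L_0$. Hence
$Q(s_i)-x_i\in\ell^\nu E_{t_i}(k_g)$, and this point has order prime to
$\ell$.
\end{proof}

\begin{rem}
Theorem~\ref{thm:points} is a counterpart, for non-constant families, of
the theorem of \cite{bt} that every $k$-point of a Jacobian is a multiple
of a point of the curve; see also \cite{poonen}. The use of
overconvergent isocrystals to control \'etale Kummer classes follows
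Ambrosi \cite{ambrosi}.
\end{rem}

\section{Torsors}
\label{sect:torsors}

\begin{thm}
\label{thm:torsors}
Let $c\in H^1(k(t),E)$ be a class of order prime to $p$ which is trivial
over every completion of $k(t)$. Then $c$ is killed by a rational base
change.
\end{thm}

\begin{proof}
By induction on the order, we may assume that $c$ has prime order
$\ell$. Apply Lemma~\ref{lemm:mult}, and use the construction of
Section~\ref{sect:twists} with $m=\ell$, $r=1$ and any $t_1$. Lift $c$
to $\bar c\in H^1(k(t),E[\ell])$. Everywhere locally, $\bar c$ is the
Kummer class of a point. In particular it is unramified on $U$, and we
may assume that it comes from $H^1(U_{\F_q},E[\ell])$. Since $h$ has
degree $\ell$, the diagonal embeds $\Z/\ell$ in $M/\ell$. So for
$g\in S(k)$ the class $g^*\bar c$ gives a class
$c_g\in H^1(B_g,\cA[\ell])$. Here $B_g$ is a curve over $k$. Write
$T=T_\ell\cA$.

We claim that $c_g$ lifts to a class $e\in H^1(B_g,T)$ whose image in
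$H^1(B_g,\cF)$ lies in $\cV_g$. Let $K_v$ be the local field at a point
$v\in\P^1\setminus B_g$. We first lift the local component of $c_g$ to a
torsion class $e_v\in H^1(K_v,T)$. There are two cases.

Suppose that $h$ is totally ramified at $v$. This happens at
$v=\infty$ if $\ell$ is odd, and at $v=\pm2$ if $\ell=2$. Then inertia
acts unipotently on $V_\ell E$, and has no invariants in $M\otimes\Q$.
So the whole group $H^1(K_v,T)$ is torsion. A lift exists because
$H^2(K_v,T)=0$.

At any other $v$, the fibre of $h$ has a $K_v$-rational point $w$; for
$v=\pm2$ it lies above $w=\pm2$. The element
$\sum_{w'}[w']-\ell[w]$ of $M$, with the sum taken over the geometric
fibre, defines a map $T_\ell E\to T$ of local Galois modules which lifts
the diagonal embedding. The local component of $g^*\bar c$ is the
reduction of the Kummer class of a point in $H^1(K_v,T_\ell E)$. That
class is torsion, since $\varprojlim E(K_v)/\ell^\nu$ is finite. We take
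its image as $e_v$.

Since $B_g$ is affine, $c_g$ has a lift to $H^1(B_g,T)$. Its local
components differ from the $e_v$ by multiples of $\ell$. Fix a point
$v_0$ at which $h$ is totally ramified. The map
$$
H^1(B_g,T)\to\bigoplus_{v\ne v_0}H^1(K_v,T)
$$
is surjective, because its cokernel embeds in $H^2$ of the affine curve
$\P^1\setminus\{v_0\}$ with coefficients in the extension of $T$ by
zero. We can therefore correct the lift so that its component is $e_v$
for all $v\ne v_0$. All its local components are now torsion, so a
multiple of it comes from $H^1_c$. This proves the claim.

Shrink $S$ so that $R^1\beta_*T$ and $R^1\beta_*\cA[\ell]$ are lisse and
commute with base change. The classes $c_g$ form a global section of the
second sheaf. At the base point, the images of the classes $e$ in the
claim form a non-empty subset $\Omega\subset V$. It is stable under
translation by a lattice, hence open. By Lemma~\ref{lemm:frob}(a), we
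find a closed point $g$ and a lift $e$ of $c_g$ whose image spans the
$\Lambda$-line of Frobenius invariants in $\cV_g$, the eigenvalue $1$
being simple.

By Corollary~\ref{coro:rank}, $A_g(F_g)\otimes\Q$ is a non-zero vector
space over $\Q(\zeta_\ell+\zeta_\ell^{-1})$. The Kummer map embeds it in
this line, so its image spans the line over $\Q_\ell$. By
Lemma~\ref{lemm:kummer}, applied over $k(u)$, the class $c_g$ maps to
zero in $H^1(k(u)^{\rm perf},A_g)$. Its further image in
$H^1(k(w)^{\rm perf},E)$ is the pull-back of $c$. So $c$ is killed by
$s\mapsto g(h(s^{p^b}))$ for some $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication $(3)\Rightarrow(2)$ is clear. Each $m_i$ divides the
index, and so is prime to $p$. The normalization of a rational
multisection is a cover $\P^1\to\P^1$ whose ramification indices at the
$i$-th multiple fibre are divisible by $m_i$. Its separable part has the
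same property, and the Riemann--Hurwitz formula gives
$(2)\Rightarrow(1)$.

Assume (1). Then $s\le2$, or $(m_1,m_2,m_3)$ is a Platonic triple. The
quotient by a finite subgroup of ${\rm PGL}_2(k)$ of order prime to $p$
gives a cover $\P^1\to\P^1$ whose ramification indices at the $i$-th
multiple fibre are divisible by $m_i$. After this base change and
normalization, every fibre has a component of multiplicity one. By
Hensel's lemma, the generic fibre then has points over all completions.
Its class in the Weil--Ch\^atelet group of its Jacobian is killed by the
index of $X$. Theorem~\ref{thm:torsors} gives (2).

Finally, assume (2), with no condition on the index. Base change to the
normalization of the multisection gives a non-isotrivial elliptic
surface $X'\to\P^1$ with a section, and a dominant rational map
$X'\dashrightarrow X$. Let $X_t$ be a fibre in $X^\circ$, and let
$X'_{t'}$ be a fibre above it. Resolve the map by blowing up points.
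Since $X_t$ contains no rational curves, the exceptional curves over
$t'$ are contracted. So the map is a morphism near $X'_{t'}$. It sends
$X'_{t'}$ onto $X_t$, because the resolution maps onto the normalization
of $X\times_{\P^1}\P^1$. Thus $X'_{t'}$ has a non-rational component. As
$X'$ has a section, this fibre is smooth. Hence any finite subset of
$X^\circ(k)$ lifts to smooth fibres of $X'$. Theorem~\ref{thm:points}
gives a rational multisection of $X'$ through the lifts, and its image
in $X$ is the required curve.
\end{proof}

\begin{rem}
Schoen used Chebotarev's theorem to find Frobenius-fixed classes in
vanishing cohomology, assuming the Tate conjecture to make them
algebraic \cite{schoen}. In the language of \cite{cm}, the proof of
Theorem~\ref{thm:torsors} makes $c$ visible. Varying a Selmer group in a
family until a given class must come from a point is also the principle
of Swinnerton-Dyer's method over number fields \cite{ctssd}.
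\end{rem}

\section{Applications}
\label{sect:appl}

Theorem~\ref{thm:main} passes to fibrations of any dimension.

\begin{coro}
\label{coro:higher}
Let $Y$ be a smooth projective separably rationally connected variety
over $k$, and let $\pi\colon X\to Y$ be a proper morphism. Assume that
over a dense open set $Y^\circ$ it is smooth, and that its fibres there
are curves of genus one with non-constant $j$-invariant. Assume that the
index of the generic fibre is prime to $p$, and that outside a closed
subset of $Y$ of codimension at least two, every fibre contains a point
where $\pi$ is smooth. Then every finite subset of
$\pi^{-1}(Y^\circ)(k)$ lies on an irreducible rational curve.
\end{coro}

\begin{proof}
Add two points whose fibres have different $j$-invariants. There is a
morphism $\P^1\to Y$ which passes through the images of all the points
and avoids the closed subset, which we take disjoint from $Y^\circ$
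\cite[II.3.7, IV.3.9]{kollar}. The pull-back of $X$ is a non-isotrivial
curve of genus one over $k(t)$, with points over all completions. Since
$Y^\circ$ is smooth, a generically trivial torsor under an abelian
scheme over $Y^\circ$ is trivial. So the class of $\pi^{-1}(Y^\circ)$,
and hence that of our curve, is killed by the index. By
Theorem~\ref{thm:torsors} the corresponding elliptic surface has a
rational multisection. Now apply the implication $(2)\Rightarrow(3)$ of
Theorem~\ref{thm:main}.
\end{proof}

\begin{coro}
\label{coro:cy}
Every $k$-point of $X$ lies on a rational curve in each of the following
cases:
\begin{enumerate}
\item $X$ is a Weierstrass fibration with non-constant $j$-invariant
over a smooth projective separably rationally connected variety;
\item $p\ne3$, and $X\subset\P^2\times\P^n$ is a general hypersurface of
bidegree $(3,e)$, with $n,e\ge1$;
\item $X$ is a K3 surface with a non-isotrivial elliptic fibration.
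\end{enumerate}
In each case, any finite set of points in smooth fibres lies on a single
irreducible rational curve.
\end{coro}

\begin{proof}
The singular fibres are covered by rational curves. In (1) and (2),
apply Corollary~\ref{coro:higher}. In (1), the map is smooth along the
zero section. In (2), the index divides $3$, and the fibres without a
smooth point are defined by cubes of linear forms. These occur in
codimension at least seven. In (3), an ample linear system contains a
sum of rational curves \cite{ll}. One of them is a multisection, so
Theorem~\ref{thm:main} applies.
\end{proof}

\begin{rem}
The last section of the preprint version of \cite{bt-k3} conjectures
that every $k$-point of a simply connected variety with trivial
canonical class lies on a rational curve. The examples given there are
built from quotients by finite groups. Corollary~\ref{coro:cy} gives
families in every dimension: anticanonical Weierstrass fibrations over
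$\P^n$, and case (2) with $e=n+1$. Elliptic K3 surfaces were known to
contain infinitely many rational curves, by \cite{tayou} in the
non-isotrivial case; see \cite{cgl} for general K3 surfaces. Ulmer
proved that analytic ranks are unbounded in suitable towers of rational
function fields \cite{ulmer07}. These results do not prescribe points on
the curves.
\end{rem}

\begin{rem}
Theorem~\ref{thm:main} is not explained by unirationality. By
Lemma~\ref{lemm:frob}(b), every non-isotrivial elliptic surface with a
section has a rational base change on whose $H^2(\Q_\ell(1))$ Frobenius
has an eigenvalue that is not a root of unity. That surface is not
uniruled. Neither are its further base changes, whose geometric genus is
unbounded.
\end{rem}

Three cases remain outside our argument. We do not know whether a
locally trivial torsor of order $p$ is always split by a rational base
change. We say nothing about K3 surfaces without an elliptic fibration.
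Finally, the twists of a constant elliptic curve have no forced zero. If
$C$ is hyperelliptic and $E_0$ is an elliptic curve, a non-torsion
rational multisection of $(C\times E_0)/\pm1$ requires a hyperelliptic
curve dominating both $C$ and $E_0$. This leads back to the question of
\cite{bt} on hyperelliptic curves in abelian varieties over $k$.

\end{document}
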